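\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Meas}{Meas}

\title[The harmonic oscillator with a bounded potential]{Reducibility for the quantum harmonic oscillator with a bounded potential}
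\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an abstract reducibility theorem for time quasi-periodic perturbations of the 1D quantum harmonic oscillator. The decay assumption of Gr\'ebert and Thomann is replaced by a property which every bounded potential has. As an application, the oscillator with a small potential, smooth in time and merely bounded and measurable in space, is reducible for most frequencies. This answers a question of Eliasson. For time-periodic potentials no smallness is needed, and almost every frequency is allowed. The conjugacy is strongly continuous, and an example shows that in general it cannot be continuous in operator norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T=-\partial_x^2+x^2$ on $L^2=L^2(\R)$. Let $(h_j)_{j\ge0}$ be the Hermite basis, so that $Th_j=(2j+1)h_j$, and set $\cH^p=D(T^{p/2})$. For a real function $V$ on $\T^n\times\R$, where $\T=\R/2\pi\Z$, we consider the equation
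\begin{equation}\label{LS}
i\partial_tu=Tu+\eps V(\theta+t\om,x)u .
\end{equation}
We denote by $\cS(t,\theta)$ its propagator from time $0$ to time $t$, and by $K=-i\om\cdot\partial_\theta+T+\eps V$ its Floquet operator on $L^2(\T^n\times\R)$.

The stability problem for \eqref{LS} goes back to Enss and Veseli\'c \cite{EV}. W.-M. Wang \cite{Wang} proved that $K$ has pure point spectrum for certain small, spatially localized potentials. Gr\'ebert and Thomann \cite{GT} proved a KAM theorem under a decay assumption on the Hessian of the perturbation. They deduced that \eqref{LS} is reducible for small $\eps$ and most $\om$, if $V$ is analytic in $\theta$, decays like a power of $|x|$, and has two bounded derivatives in $x$ \cite[Theorems 1.2 and 7.1]{GT}.

This hypothesis was relaxed to logarithmic decay in \cite{WL}, and to the boundedness of $V$ and $x\partial_xV$ in \cite{LW}. Potentials in symbol classes are treated in \cite{Bam}. For bounded potentials, the best result we know is that of Haus and Z. Wang \cite{HW}, who assume
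\begin{equation}\label{HW}
|V|\le C,\qquad |\partial_xV|\le C(1+|x|)^\delta,\qquad \delta<1 .
\end{equation}
In 2011 Eliasson asked whether the boundedness of $V$ is enough. The question is stated as open in \cite{HW}. The obstacle is that the second Melnikov conditions can no longer be imposed uniformly along the spectrum.

We show here that boundedness is enough. We use the following notion of reducibility.

\begin{defi}\label{def:red}
The equation is \emph{reducible} if
\begin{equation}\label{conj}
\cS(t,\theta)=\cU(\theta+t\om)\,e^{-itH_\infty}\,\cU(\theta)^{-1}\qquad\text{for all }t\in\R,\ \theta\in\T^n,
\end{equation}
where $\cU$ is a strongly continuous map from $\T^n$ to the unitary group of $L^2$, $\cU(0)=I$, and
\begin{enumerate}
\item[(a)] $H_\infty$ is self-adjoint on the domain $\cH^2$ and has an orthonormal basis of eigenvectors;
\item[(b)] $\cU(\theta)^{\pm1}$ is bounded on $\cH^p$ for $0\le p\le2$, uniformly in $\theta$;
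\item[(c)] $\cU(\cdot)f\in C^1(\T^n;L^2)$ for every $f\in\cH^2$.
\end{enumerate}
\end{defi}

Fix a bounded cube $\Pi\subset\R^n$. For $0<\gamma<1$ let
\[
\cD_\gamma=\big\{\om\in\Pi:\ |k\cdot\om-2m|\ge\gamma|k|^{-n-1}\ \text{ for all }k\in\Z^n\setminus\{0\},\ m\in\Z\big\}.
\]
Then $\Meas(\Pi\setminus\cD_\gamma)\le C\gamma$.

\begin{theo}\label{thm:main}
There are integers $r,\kappa$, depending only on $n$, such that the following holds whenever $\partial_\theta^mV\in L^\infty(\T^n\times\R)$ for $|m|\le r$.
\begin{enumerate}
\item[(i)] There is $c>0$ such that, if $|\eps|\le c\gamma^\kappa$, then \eqref{LS} is reducible for almost every $\om\in\cD_\gamma$. Thus the exceptional subset of $\Pi$ has measure $O(|\eps|^{1/\kappa})$.
\item[(ii)] If $n=1$, then for every $\eps\in\R$, \eqref{LS} is reducible for almost every $\om\in\R$.
\end{enumerate}
\end{theo}

No decay and no continuity in $x$ are assumed, and in (ii) there is no smallness condition. Definition \ref{def:red} gives at once the following consequence.

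\begin{coro}
For these $\eps$ and $\om$, the spectrum of $K$ is pure point and all solutions of \eqref{LS} are almost periodic in $L^2$. Moreover, for $0\le p\le2$,
\[
C^{-1}\|u(0)\|_{\cH^p}\le\|u(t)\|_{\cH^p}\le C\|u(0)\|_{\cH^p}\qquad\text{for all }t\in\R .
\]
\end{coro}

The conjugacies in \cite{GT,HW} are continuous in operator norm and close to the identity. We recover these properties under a H\"older condition which contains \eqref{HW} as the case $\alpha=1$.

\begin{theo}\label{thm:norm}
Assume in addition that, for some $0\le\delta<\alpha\le1$,
\begin{equation}\label{holder}
|V(\theta,x)-V(\theta,y)|\le C|x-y|^\alpha(1+|x|)^\delta\qquad\text{for }|x-y|\le1 .
\end{equation}
Then Theorem \ref{thm:main} holds, with $r,\kappa$ depending on $n$ and $\alpha-\delta$, for a conjugacy $\cU$ of class $C^1$ in operator norm. In case (i) we have $\|\cU-I\|_{C^1}\le C_\gamma|\eps|$ for $\om$ outside a subset of $\Pi$ of measure at most $C\gamma$.
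\end{theo}

For general bounded potentials, on the other hand, norm continuity is impossible.

\begin{theo}\label{thm:ex}
There is a smooth real function $V$ on $\T\times\R$, entire in $\theta$ and bounded on each strip $|\mathrm{Im}\,\theta|\le\sigma$, such that
\[
\sup_{\theta\in\T}|\partial_x^mV(\theta,x)|=o(|x|^m)\quad\text{as }|x|\to\infty,\qquad m=0,1,2,\dots,
\]
and such that for every $\eps\neq0$ and every $\om\ne0$,
\begin{equation}\label{noneq}
\limsup_{\theta\to0}\ \sup_{t\in\R}\|\cS(t,\theta)-\cS(t,0)\|>0 .
\end{equation}
In particular, \eqref{conj} does not hold for any norm continuous map $\cU$ with values in the invertible operators.
\end{theo}

Viewing $V$ as a function of $\theta_1$ gives an example for each $n$. It satisfies \eqref{holder} with $\delta=\alpha$, for every $\alpha\in(0,1]$. Hence the ranges $\delta<1$ in \eqref{HW} and $\delta<\alpha$ in \eqref{holder} are sharp. Since $V$ tends to $0$ at infinity, the power decay in \cite[Theorem 7.1]{GT} cannot be replaced by mere convergence to $0$ either. Thus the answer to Eliasson's question is positive in the strong topology and negative in the norm topology.

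Our results have some limits. They concern the linear equation only, and for $n\ge2$ we do not remove the smallness of $\eps$. The integer $r$ is very large. When $V$ is analytic in $\theta$ we do not prove that $\cU$ is analytic, as is done in \cite{GT,HW} under their hypotheses.

\section{Statement of the abstract result}

\subsection{The assumptions on the perturbation}

We replace $\eps V$ by a family $P(\theta)$ of bounded self-adjoint operators on $L^2$, with Fourier coefficients $\hat P(k)$. We write $|k|=\max|k_i|$, $\la k\ra=1+|k|$ and
\[
|P|_m=\sum_{k\in\Z^n}\la k\ra^m\|\hat P(k)\| .
\]
Let $S$ be the shift $Sh_j=h_{j+1}$, and let $P_{ij}=(h_i,Ph_j)$. The commutator $[P,S]$ has the entries
\[
\Delta_{ij}(P)=P_{i,j+1}-P_{i-1,j}\qquad(P_{-1,j}=0).
\]
We call an integer $J>L$ an \emph{$L$-window} if
\[
|\Delta_{ij}(P(\theta))|\le L^{-2}\qquad\text{for all $\theta\in\T^n$ and all }|i-J|,|j-J|\le L .
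\]
Near such a $J$, the matrix of $P$ is almost a Toeplitz matrix.

Fix an integer $b\geq2$ and set
\[
\lambda=2(n+3)^2,\quad A=b\lambda+n+4,\quad B=30A^2,\quad \kappa=(n+3)B,\quad s=A(\kappa+n).
\]

\begin{assumption}[Regularity]\label{A1}
$|P|_{3s}\le M$ for some $M\ge1$.
\end{assumption}

\begin{assumption}[Windows]\label{A2}
There is $L_0\geq2$ such that, for each integer $L\ge L_0$, any $L^b$ consecutive nonnegative integers contain an $L$-window.
\end{assumption}

The following stronger condition is used only for the estimates in operator norm.

\begin{assumption}[Uniform windows]\label{A3}
For each integer $L\ge L_0$, every $J\ge L^b/2$ is an $L$-window.
\end{assumption}

For a quadratic Hamiltonian, the decay assumption of \cite{GT} gives $|P_{ij}|\le C(\la i\ra\la j\ra)^{-\beta}$ with $\beta>0$. This implies Assumption \ref{A3} for large $b$.

\subsection{Statement of the abstract theorem}

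\begin{theo}\label{thm:abs}
Under Assumptions \ref{A1} and \ref{A2} there is $c=c(n,\Pi,b,L_0,M)>0$ such that the equation $i\partial_tu=(T+P(\theta+t\om))u$ is reducible for almost every $\om\in\cD_\gamma$ in each of the cases
\[
\text{\rm(i)}\ \ |P|_{3s}\le c\gamma^\kappa,\qquad\qquad\text{\rm(ii)}\ \ n=1 .
\]
If Assumption \ref{A3} holds, then $\cU$ is $C^1$ in operator norm. In case {\rm(i)} we then have $\|\cU-I\|_{C^1}\le C_\gamma|P|_{3s}$ outside a subset of $\Pi$ of measure at most $C\gamma$.
\end{theo}

\subsection{General strategy}

We regard $K=-i\om\cdot\partial_\theta+T+P$ as an operator on $\ell^2(\Z^n;L^2)$ and prove that its generalized eigenfunctions decay. Instead of excluding all resonances, we show that for every Diophantine $\om$ they form clusters of polynomial size. Frequencies are removed only afterwards, by the Borel--Cantelli lemma, so finitely many scales may be resonant.

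Several ingredients are classical. Multiscale analysis is due to Fr\"ohlich and Spencer \cite{FS}, and it was applied to \eqref{LS} in \cite{Wang}. Chains of resonant sites and the elimination of double resonances are used as in the work of Bourgain \cite{Bou}, and scales with polynomial bounds as in \cite{BB}. Local maxima of eigenfunctions are a central tool in \cite{JL}. Reducibility for almost all parameters, by conjugacies far from the identity, goes back to Eliasson \cite{Eli}. Asymptotic Toeplitz structure is exploited in \cite{EK}, and the differences $\Delta_{ij}$ in \cite{LW,HW}. The new points are that one window in each long interval suffices to break the chains (Lemma \ref{lem:chain}), and that every bounded potential has such windows (Lemma \ref{lem:pot}).

\subsection*{Plan of the proof}
Section \ref{S3} studies the spectrum of $K$ in finite volume. Section \ref{S4} gives the passage from one scale to the next, and Section \ref{S5} proves Theorem \ref{thm:abs}. Theorems \ref{thm:main} and \ref{thm:norm} are deduced in Section \ref{S6}, and Theorem \ref{thm:ex} is proved in Section \ref{S7}.

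\subsection*{Notations}
In Sections \ref{S3}--\ref{S5}, Assumptions \ref{A1} and \ref{A2} are in force. The constants $c,C$ depend only on $n,\Pi,b,L_0,M$, and $c_\gamma,C_\gamma$ may also depend on $\gamma$. Scalar products are antilinear in the first variable, and all scales $N$ are integers.

\section{The linear step}\label{S3}

Let $Q_N=\{k\in\Z^n:|k|\le N\}$. Let $K_N$ be the compression of $K$ to $\ell^2(Q_N;L^2)$, and let $\Sigma_N$ be its spectrum, which is discrete. We have $\|K_N-T\|\le CN$. Comparison with the case $P=0$ by the min-max principle gives
\begin{equation}\label{count}
\text{an interval of length $\ell\ge1$ contains at most $CN^n\ell$ eigenvalues of $K_N$.}
\end{equation}
Given $E\in\R$, a point $k\in\Z^n$ is \emph{$N$-resonant} if
\[
\dist(E-k\cdot\om,\Sigma_N)\le N^{-\kappa}.
\]

\subsection{Chains of resonances}

Inside a window, the spectrum is almost $2$-periodic.

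\begin{lemm}\label{lem:ladder}
Let $N\ge C$, $L=N^\lambda$, and let $J$ be an $L$-window. If $E'\in\Sigma_N$ and $|E'-2J|\le L/4$, then $\dist(E'+2,\Sigma_N)\le CN^{n+1}/L$.
\end{lemm}

\begin{proof}
Let $\pi$ be the projector on the span of the $h_j$ with $|j-J|\le L$, and let $Y$ be the compression of $[P,S]$ to $\ell^2(Q_N;L^2)$. Then $\|Y\|\le2M$ and $\|\pi Y\pi\|\le3/L$. A unit eigenvector $\phi$ of $K_N$ with eigenvalue $e$ satisfies $\|(T-e)\phi\|\le CN$. Hence
\begin{equation}\label{inwin}
\|(1-\pi)\phi\|\le CN/L\qquad\text{if }|e-2J|\le L/2 .
\end{equation}

Take $\phi$ with eigenvalue $E'$. Since $TS=S(T+2)$, we have
\[
(K_N-E'-2)S\phi=Y\phi .
\]
So at least $3/4$ of the spectral measure of the unit vector $S\phi$ lies within $4M$ of $E'+2$. By \eqref{count} there is a unit eigenvector $\phi'$, with eigenvalue $E''$ in this range, such that $|(\phi',S\phi)|\ge cN^{-n/2}$. By \eqref{inwin},
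\[
|E''-E'-2|\,|(\phi',S\phi)|=|(\phi',Y\phi)|\le CN/L. \qedhere
\]
\end{proof}

\begin{lemm}\label{lem:chain}
There is $C_0\geq3$ such that the following holds for $\om\in\cD_\gamma$, $N\ge C_0/\gamma$ and $E\in\R$. There is no sequence of $\ell=N^{A-3}$ distinct $N$-resonant points $k_1,\dots,k_\ell$ with $|k_{i+1}-k_i|\le4N^2$.
\end{lemm}

\begin{proof}
Assume that such a sequence exists, and put $x_i=E-k_i\cdot\om$ and $L=N^\lambda$. Note that $\gamma\ge1/N$.

$\bullet$ \emph{The sequence meets a window.} For $i\ne i'$ we have $0<|k_i-k_{i'}|\le N^A$, hence
\[
|x_i-x_{i'}|\ge N^{-1-A(n+1)}>2N^{-\kappa}.
\]
So the $x_i$ are close to $\ell$ distinct eigenvalues, and \eqref{count} gives
\[
\max x_i-\min x_i\ge c\ell N^{-n}=cNL^b .
\]
Since $\min x_i\ge-CN$, the interval $[\min x_i,\max x_i]$ contains $2J$ for $L^b$ consecutive integers $J\ge0$. By Assumption \ref{A2}, one of them is an $L$-window. For this $J$, the bound $|x_{i+1}-x_i|\le CN^2$ gives an index $i_0$ with $|x_{i_0}-2J|\le CN^2$.

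$\bullet$ \emph{It cannot stay in the window.} By \eqref{count}, choose $p\le CN^n$ larger than the number of eigenvalues in any interval of length $4$. Take $p$ consecutive indices, including $i_0$. For these indices,
\[
|k_i-k_{i'}|\le CN^{n+2},\qquad |x_i-2J|\le R:=CN^{n+2}.
\]
Choose integers $0\le m_i\le R+1$ with $x_i+2m_i\in[2J+R,2J+R+2)$. Applying Lemma \ref{lem:ladder} $m_i$ times, we obtain
\[
\dist(x_i+2m_i,\Sigma_N)\le\eta:=N^{-\kappa}+CN^{2n+3-\lambda}<1 .
\]
The lemma applies each time, because the eigenvalues involved stay within $R+3\le L/4$ of $2J$.

By the choice of $p$, two of the numbers $x_i+2m_i$ are $\eta$-close to the same eigenvalue. Therefore
\[
cN^{-1-(n+1)(n+2)}\le|(k_i-k_{i'})\cdot\om-2(m_i-m_{i'})|\le2\eta .
\]
This is false for large $N$, since $\kappa>\lambda>(n+1)(n+2)+2n+4$.
\end{proof}

\subsection{Double resonances}

\begin{lemm}\label{lem:double}
For $N\ge3$ there is $\mathcal B_N\subset\Pi$, with $\Meas\mathcal B_N\le C/N$, such that the following holds for $\om\in\Pi\setminus\mathcal B_N$. If $k,k'$ are $N$-resonant for the same $E$, and $|E-k\cdot\om|+1\le N^B$, then $|k-k'|<N^2$ or $|k-k'|>N^B$.
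\end{lemm}

\begin{proof}
Let $e_1(\om)\le e_2(\om)\le\dots$ be the eigenvalues of $K_N$. By the min-max principle they are $N$-Lipschitz in each coordinate of $\om$. If the conclusion fails, then
\begin{equation}\label{dr}
|e_a(\om)-e_{a'}(\om)-q\cdot\om|\le2N^{-\kappa}
\end{equation}
for some $N^2\le|q|\le N^B$ and some eigenvalues not exceeding $CN^B$. As $K_N\ge T-CN$, their indices satisfy $a,a'\le CN^{n+B}$.

Fix $(a,a',q)$ and choose $i$ with $|q_i|=|q|$. The function in \eqref{dr} is monotone in $\om_i$, with slope at least $N^2-2N\ge1$ in modulus. So \eqref{dr} defines a set of measure at most $CN^{-\kappa}$. The union $\mathcal B_N$ of these sets has measure at most $CN^{nB+2(n+B)-\kappa}\le C/N$.
\end{proof}

\section{The multiscale step}\label{S4}

\subsection{Peaks}

A \emph{generalized eigenfunction} with energy $E$ is a nonzero sequence $\psi=(\psi_k)_{k\in\Z^n}$ in $\cH^2$ such that $\|\psi_k\|=O(\la k\ra^n)$ and
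\begin{equation}\label{eig}
(k\cdot\om+T-E)\psi_k+\sum_{k'}\hat P(k-k')\psi_{k'}=0\qquad\text{for all }k\in\Z^n .
\end{equation}
Its translate $(\psi_{k+k_0})_k$ has energy $E-k_0\cdot\om$. We use this freely to move a given point to the origin.

Set $w_N(k)=(1+|k|/N)^s$, so that $w_N(k+k')\le w_N(k)w_N(k')$. We call $k_0$ an \emph{$N$-peak} of $\psi$ if
\[
\|\psi_k\|\le w_N(k-k_0)\|\psi_{k_0}\|\qquad\text{for all }k .
\]
Then $\psi_{k_0}\ne0$, and $k_0$ is also a peak for every smaller scale.

\begin{lemm}\label{lem:peak}
{\rm(a)} For every $k$ and $N$ there is an $N$-peak $k^*$ such that $\|\psi_k\|\le\|\psi_{k^*}\|/w_N(k-k^*)$.

{\rm(b)} If $k$ is a $1$-peak, then $\dist(E-k\cdot\om,\sigma(T))\le|P|_s$.
\end{lemm}

\begin{proof}
(a) The function $k'\mapsto\|\psi_{k'}\|/w_N(k'-k)$ tends to $0$ at infinity. Let $k^*$ be a point where it is maximal. The inequality follows by taking $k'=k$, and $k^*$ is a peak because $w_N(k'-k)\le w_N(k'-k^*)w_N(k^*-k)$.

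(b) By \eqref{eig}, $\|(k\cdot\om+T-E)\psi_k\|\le|P|_s\|\psi_k\|$.
\end{proof}

\begin{lemm}\label{lem:cut}
Let $1\le N,D\le N'$, let $0$ be an $N'$-peak of $\psi$, and let $0\in\Lambda\subset Q_{N'}$. Let $\partial\Lambda$ be the set of points within distance $D$ of both $\Lambda$ and $\Z^n\setminus\Lambda$. If every $N$-peak is at distance at least $D$ from $\partial\Lambda$, then
\[
\dist(E,\Sigma_{N'})\le C(N')^{n/2}(N/D)^s .
\]
\end{lemm}

\begin{proof}
Normalize $\|\psi_0\|=1$. Let $k\in\partial\Lambda$, so that $|k|\le2N'$, and take $k^*$ as in Lemma \ref{lem:peak}(a). The function $d\mapsto(1+d/N')/(1+d/N)$ is nonincreasing, and $|k-k^*|\ge D$. Hence
\[
\|\psi_k\|\le w_{N'}(k)\frac{w_{N'}(k-k^*)}{w_N(k-k^*)}\le3^s\Big(\frac{1+D/N'}{1+D/N}\Big)^s\le6^s(N/D)^s .
\]
For $k\in Q_{N'}$, equation \eqref{eig} gives
\[
\big((K_{N'}-E)1_\Lambda\psi\big)_k=\sum_{k'}\big(1_\Lambda(k')-1_\Lambda(k)\big)\hat P(k-k')\psi_{k'} .
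\]
In a nonzero term with $|k-k'|\le D$ we have $k'\in\partial\Lambda$. These terms contribute at most $C(N/D)^s$. For the other terms we use $\|\psi_{k'}\|\le2^s\la k-k'\ra^s$, and they contribute at most $2^s|P|_{2s}D^{-s}$. We conclude because $\|1_\Lambda\psi\|\ge1$ and $K_{N'}$ is self-adjoint.
\end{proof}

\subsection{From one scale to the next}

For fixed $\om$, we consider the property
\[
\cR(N):\quad\text{every $N$-peak of every generalized eigenfunction is $N$-resonant.}
\]

\begin{prop}\label{prop:step}
Let $\om\in\cD_\gamma$ and $N\ge C_0/\gamma$, with $C_0$ large enough. Then $\cR(N)$ implies $\cR(N^A)$.
\end{prop}

\begin{proof}
Put $N'=N^A$ and let $0$ be an $N'$-peak. It is an $N$-peak, hence it is $N$-resonant. Let $\mathcal C$ be the set of points joined to $0$ by a sequence of $N$-resonant points with steps at most $4N^2$. By Lemma \ref{lem:chain}, $\mathcal C\subset Q_{4N^{A-1}}$.

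Set $D=N^2$ and $\Lambda=\{k:\dist(k,\mathcal C)\le2N^2\}\subset Q_{N'}$. A point $k\in\partial\Lambda$ satisfies $N^2<\dist(k,\mathcal C)\le3N^2$. The resonant points outside $\mathcal C$ are at distance more than $4N^2$ from $\mathcal C$. So $k$ is at distance more than $N^2$ from all $N$-resonant points, and by $\cR(N)$ from all $N$-peaks. Lemma \ref{lem:cut} gives
\[
\dist(E,\Sigma_{N'})\le C(N')^{n/2}N^{-s}=C(N')^{-\kappa-n/2}\le(N')^{-\kappa}. \qedhere
\]
\end{proof}

\subsection{Peaks inside a window}

The next lemma is needed only for case (ii) and for the estimates in operator norm. It requires no smallness, because a Toeplitz perturbation can be removed by a gauge transformation.

\begin{lemm}\label{lem:gauge}
There is $k_*=k_*(\gamma)$ such that the following holds for $\om\in\cD_\gamma$ and $N\ge C_\gamma$. Let $J$ be an $N^\lambda$-window, and let $k,k'$ be $1$-peaks of $\psi$ with
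\[
|E-k\cdot\om-2J|\le N^2,\qquad|E-k'\cdot\om-2J|\le N^2,\qquad|k-k'|\le20N .
\]
Then $|k-k'|\le k_*$.
\end{lemm}

\begin{proof}
We find a real number $c_J$, independent of $\psi$ and $E$, with the following property. If $0$ is a $1$-peak and $|E-2J|\le N^2$, then
\begin{equation}\label{claim}
|q\cdot\om+2m+c_J-E|\le C_\gamma N^{-n-2}\quad\text{for some }|q|\le k_*/2,\ m\in\Z .
\end{equation}
This suffices. Apply it to the translates by $k$ and $k'$, obtaining $q$ and $q'$, and subtract. For large $N$ the Diophantine condition forces $k+q=k'+q'$.

$\bullet$ \emph{The Toeplitz model.} Identify $h_{J+j}$ with $e^{ij\phi}$, so that $L^2(\R)$ becomes a subspace of $L^2(\T_\phi)$ on which $T=2J+1-2i\partial_\phi$. Extend $P$ by zero on the orthogonal complement. We write $H^{\pm1}=H^{\pm1}(\T_\phi)$. Put $X=N^{2n+14}$ and define the real function
\[
a(\theta,\phi)=\sum_{|l|\le2X}t_l(\theta)e^{il\phi},\qquad t_l=P_{J+l,J},\quad t_{-l}=\overline{t_l}\quad(l\ge0).
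\]
Its Fourier coefficients in $\theta$ satisfy $\|\hat a(k)\|_{L^2}\le2\|\hat P(k)\|$.

Let $Y=a-P$, where $a$ acts by multiplication. Since $H^1\subset L^\infty$, the operator $\hat Y(k)$ maps $H^1\to L^2$ and $L^2\to H^{-1}$ with norm at most $C\|\hat P(k)\|$.

Let $\pi$ be the projector on the modes $|j|\le X$. Moving along diagonals and using the window property, we see that the entries of $\pi Y(\theta)\pi$ are at most $XN^{-2\lambda}$. Hence $\|\pi Y(\theta)\pi\|\le3X^2N^{-2\lambda}\le3/X$. Also, $1-\pi$ has norm at most $1/X$ from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. Therefore
\[
\|\hat Y(k)\|_{H^1\to H^{-1}}\le C\min(X^{-1},\la k\ra^{-3s})\le CX^{-1/2}\la k\ra^{-3s/2}.
\]

Normalize $\|\psi_0\|=1$, so that $\|\psi_k\|\le\la k\ra^s$. By \eqref{eig}, $\|\psi_k\|_{H^1}\le CN^2\la k\ra^{s+1}$. With $\mathcal L=-i\om\cdot\partial_\theta-2i\partial_\phi$, we thus have
\[
(\mathcal L+2J+1+a-E)\psi=Y\psi,\qquad\|(Y\psi)_k\|_{H^{-1}}\le CN^2X^{-1/2}\la k\ra^{s+1}.
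\]

$\bullet$ \emph{The gauge.} Let $[a]$ be the mean of $a$, and let $F$ be the solution with mean zero of $(\om\cdot\partial_\theta+2\partial_\phi)F=[a]-a$. For $(k,l)\ne0$ we have $|k\cdot\om+2l|\ge c_\gamma\la l\ra\la k\ra^{-n-2}$. Hence $F$, and so also $e^{\pm iF}$, has norm at most $C_\gamma$ in the Banach algebra defined by $\sum_k\la k\ra^{2s}\|\hat g(k)\|_{H^1}$.

Set $z=e^{-iF}\psi$ and $c_J=2J+1+[a]$. All the convolutions in $k$ converge absolutely, and we obtain $(\mathcal L+c_J-E)z=e^{-iF}Y\psi$. If $z_{q,m}$ are the Fourier coefficients of $z$ in $(\theta,\phi)$, this gives
\begin{equation}\label{zqm}
|q\cdot\om+2m+c_J-E|\,|z_{q,m}|\le C_\gamma N^2X^{-1/2}\la q\ra^{s+1}\la m\ra .
\end{equation}
Moreover $\|z_q\|_{L^2}\le C_\gamma\la q\ra^s$ and $\|z_q\|_{H^1}\le C_\gamma N^2\la q\ra^{s+1}$.

Consider the identity $\psi_0=\sum_q\widehat{e^{iF}}(-q)z_q$. If $k_*(\gamma)$ is large, the terms with $|q|>k_*/2$ contribute at most $1/2$ in norm. So $\|z_q\|_{L^2}\ge c_\gamma$ for some $|q|\le k_*/2$. By the $H^1$ bound, there is then $|m|\le C_\gamma N^2$ with $|z_{q,m}|\ge c_\gamma/N$. Now \eqref{zqm} gives \eqref{claim}, because $N^5X^{-1/2}=N^{-n-2}$.
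\end{proof}

\section{Iteration and convergence}\label{S5}

\subsection{The iterative lemma}

\begin{lemm}\label{lem:iter}
Let $\om\in\cD_\gamma$. In both cases of Theorem \ref{thm:abs} there is $N_0\ge C_0/\gamma$, independent of $\om$, such that $\cR(N_\nu)$ holds for all the scales $N_\nu=N_0^{A^\nu}$, $\nu\ge0$. In case {\rm(i)} we can take $N_0=\lceil C_0/\gamma\rceil$.
\end{lemm}

\begin{proof}
By Proposition \ref{prop:step} it is enough to prove $\cR(N_0)$.

$\bullet$ \emph{Case (i).} Every point of $\sigma(T)$ is within $|P|_0$ of $\Sigma_{N_0}$. By Lemma \ref{lem:peak}(b), a peak $k$ therefore satisfies $\dist(E-k\cdot\om,\Sigma_{N_0})\le2|P|_s$. This is at most $N_0^{-\kappa}$ if $c$ is small.

$\bullet$ \emph{Case (ii).} Here $n=1$ and $|\om|\ge\gamma$. Take $N\ge C_\gamma$ and $N_0=N^A$, and let $0$ be an $N_0$-peak. We claim that there are integers $k^\pm\in\pm[N_0/8,N_0]$ at distance more than $2N$ from all $1$-peaks.

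The map $k\mapsto E-k\om$ sends the real interval $I=\pm[N_0/4,N_0/2]$ onto an interval of length at least $\gamma N_0/4$. If the midpoint of the image is at most $-M$, then by Lemma \ref{lem:peak}(b) one half of $I$ contains no $1$-peak, and we take $k^\pm$ near the middle of that half.

Otherwise the image contains $2J$ for $N^{b\lambda}$ consecutive integers $J\ge0$, and one of these is an $N^\lambda$-window. For this $J$, choose an integer $k_J$ within distance $1$ of $I$ such that $|E-k_J\om-2J|\le|\om|$. By Lemma \ref{lem:gauge}, the $1$-peaks in $[k_J-10N,k_J+10N]$ lie in an interval of length $k_*$. So there is a subinterval of length $5N$ free of $1$-peaks, and we take $k^\pm$ near its middle. The claim follows.

We now apply Lemma \ref{lem:cut} with the scales $1$ and $N_0$, with $D=N$ and $\Lambda=[k^-,k^+]\cap\Z$. It gives $\dist(E,\Sigma_{N_0})\le CN_0^{1/2}N^{-s}\le N_0^{-\kappa}$.
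\end{proof}

\subsection{Decay of the eigenfunctions}

By Lemma \ref{lem:double} and the Borel--Cantelli lemma, for almost every $\om\in\cD_\gamma$ there is $\nu_0$ such that $\om\notin\mathcal B_{N_\nu}$ for all $\nu\ge\nu_0$. We fix such an $\om$. In the rest of this section, $C'$ denotes constants which may also depend on $\gamma$ and $N_{\nu_0}$.

We call a unit eigenvector $\psi$ of $K$ \emph{centred} if $\|\psi_k\|$ is maximal at $k=0$.

\begin{lemm}\label{lem:decay}
Every generalized eigenfunction satisfies $\|\psi_k\|=O(\la k\ra^{-s/2})$. If $\psi$ is a centred eigenvector with eigenvalue $E$, then
\begin{equation}\label{sule}
\|\psi_k\|\le C|k|^{-s/2}\qquad\text{for }|k|\ge R(E):=\max\big(N_{\nu_0}^3,\la E\ra^{1/(10A)}\big).
\end{equation}
\end{lemm}

\begin{proof}
Normalize $\psi$ so that $\|\psi_k\|\le\la k\ra^n$. Let $N=N_\nu$ with $\nu\ge\nu_0$, and suppose that
\begin{equation}\label{near}
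\text{there is an $N$-peak $k^*$ with $|k^*|\le N^2$ and $|E-k^*\cdot\om|+1\le N^B$.}
\end{equation}
By $\cR(N)$ and Lemma \ref{lem:double}, every $N$-peak $k'$ satisfies $|k'|\le2N^2$ or $|k'|\ge N^B-N^2$.

Let $N^3\le|k|\le N^{3A}$. For every $N$-peak $k'$, the distance $d=|k-k'|$ is then at least $|k|/2$, and $\la k'\ra\le4d$. By Lemma \ref{lem:peak}(a),
\begin{equation}\label{annulus}
\|\psi_k\|\le\sup_{d\ge|k|/2}(4d)^n(N/d)^s\le C|k|^{n-2s/3}\le C|k|^{-s/2}.
\end{equation}
The ranges $[N_\nu^3,N_\nu^{3A}]=[N_\nu^3,N_{\nu+1}^3]$ are adjacent, so it remains to check \eqref{near}.

Fix $k_1$ with $\psi_{k_1}\ne0$. Lemma \ref{lem:peak}(a) gives an $N$-peak $k^*$ with $\|\psi_{k_1}\|w_N(k^*-k_1)\le\la k^*\ra^n$. For large $N$ this forces $|k^*|\le N^2$, since otherwise $w_N(k^*-k_1)\ge2^{-s}|k^*|^{s/2}$. So \eqref{near} holds for all large $\nu$, which proves the first assertion.

If $\psi$ is centred, no normalization is needed, and $0$ is a peak at every scale. Then \eqref{near} holds as soon as $\nu\ge\nu_0$ and $\la E\ra\le N_\nu^B$. The least such $\nu$ satisfies $\nu=\nu_0$ or $N_\nu^3=N_{\nu-1}^{3A}\le\la E\ra^{3A/B}$. This gives \eqref{sule}.
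\end{proof}

\begin{lemm}\label{lem:pp}
$K$ has an orthonormal basis of eigenvectors.
\end{lemm}

\begin{proof}
We recall the standard expansion in generalized eigenfunctions (compare \cite[\S C5]{Sim}). For $\alpha=(k,j)$ let $e_\alpha=e^{ik\cdot\theta}h_j$, and put
\[
\mu_{\alpha\beta}(I)=(e_\alpha,1_I(K)e_\beta),\qquad\mu=\sum_\alpha\la k\ra^{-2n}\mu_{\alpha\alpha}.
\]
The operator $\la k\ra^{-n}(K-i)^{-1}$ is Hilbert--Schmidt for $P=0$, hence also for bounded $P$. So $\mu$ is locally finite, and it has the same null sets as the spectral resolution of $K$.

For $\mu$-almost every $E$, the densities $m_{\alpha\beta}=d\mu_{\alpha\beta}/d\mu$ form a nonnegative matrix with $\sum_\alpha\la k\ra^{-2n}m_{\alpha\alpha}=1$. Since $|m_{\alpha\beta}|^2\le m_{\alpha\alpha}m_{\beta\beta}$, each column is square summable with the weight $\la k\ra^{-2n}$. As $\la k\ra^nKe_\alpha$ is square summable, we can pass to densities in the identity
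\[
\sum_{\alpha'}K_{\alpha\alpha'}\mu_{\alpha'\beta}(I)=\int_IE\,d\mu_{\alpha\beta}\qquad(I\text{ bounded}).
\]
Thus a nonzero column is a generalized eigenfunction.

By Lemma \ref{lem:decay} it is square summable, so $\mu$-almost every $E$ is an eigenvalue of $K$. There are only countably many eigenvalues, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abs}}

Put $H(\theta)=T+P(\theta)$. By Lemma \ref{lem:decay} and \eqref{eig}, each eigenvector $\psi(\theta)=\sum\psi_ke^{ik\cdot\theta}$ of $K$ belongs to $C^1(\T^n;L^2)\cap C(\T^n;\cH^2)$.

$\bullet$ \emph{An orthonormal frame.} Let $\psi,\psi'$ have eigenvalues $E,E'$. The function $g(\theta)=(\psi(\theta),\psi'(\theta))$ satisfies $-i\om\cdot\partial_\theta g=(E'-E)g$. So $g$ is constant if $E=E'$, and $g=0$ if $E'-E\notin\om\cdot\Z^n$.

Choose one eigenvalue in each class modulo $\om\cdot\Z^n$, and an orthonormal basis of its eigenspace. Multiply each basis vector by a suitable $e^{ik\cdot\theta}$ to make it centred. We obtain centred eigenvectors $\psi^j$, with eigenvalues $E_j$, such that $(\psi^j(\theta))_j$ is orthonormal in $L^2$ for every $\theta$. By Lemma \ref{lem:pp}, the functions $e^{ik\cdot\theta}\psi^j$ form an orthonormal basis of $L^2(\T^n;L^2)$, for the normalized Haar measure.

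We have $H\psi^j=E_j\psi^j+i\om\cdot\partial_\theta\psi^j$, and by \eqref{sule}
\begin{equation}\label{der}
\sup_\theta\|\partial_\theta\psi^j(\theta)\|\le CR(E_j)^{n+1}\le C'\la E_j\ra^{1/10}.
\end{equation}
We shall use the following fact.
\begin{equation}\label{bessel}
\begin{gathered}
\text{If $x\in\R$ and $X\ge1$, an orthonormal family of vectors $f$}\\
\text{with $\|(T-x)f\|\le X$ has at most $CX$ elements.}
\end{gathered}
\end{equation}
This follows from Bessel's inequality, because each $f$ has at least $3/4$ of its squared norm in the spectral subspace $|T-x|\le2X$. Applying it to the vectors $\psi^j(0)$, we get $\#\{j:|E_j|\le X\}\le C'X$. Hence $\sum_j\la E_j\ra^{-p}<\infty$ for every $p>1$.

$\bullet$ \emph{The frame is complete for every $\theta$.} For $f\in\cH^2$,
\[
E_j(\psi^j,f)=(\psi^j,Hf)-(i\om\cdot\partial_\theta\psi^j,f).
\]
By \eqref{der}, $|(\psi^j(\theta),f)|\le C'\la E_j\ra^{-9/10}\|f\|_{\cH^2}$. So $\sum_j|(\psi^j(\theta),f)|^2$ converges uniformly and is continuous in $\theta$. This sum is at most $\|f\|^2$, and its mean is $\|f\|^2$ by Parseval's identity. It is therefore equal to $\|f\|^2$ for all $\theta$.

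Thus $U(\theta)v=\sum_jv_j\psi^j(\theta)$ defines a strongly continuous family of unitary operators from $\ell^2$ onto $L^2$. Let $\mathcal E=\mathrm{diag}(E_j)$. Since $e^{-itE_j}\psi^j(\theta+t\om)$ solves the Schr\"odinger equation, \eqref{conj} holds with
\[
\cU(\theta)=U(\theta)U(0)^*,\qquad H_\infty=U(0)\,\mathcal E\,U(0)^* .
\]

$\bullet$ \emph{Sobolev bounds.} By \eqref{der} and the Cauchy--Schwarz inequality,
\begin{equation}\label{rel}
\sum_j|v_j|\sup_\theta\|\partial_\theta\psi^j(\theta)\|\le C'\|\la\mathcal E\ra^{3/4}v\| .
\end{equation}
So, on finitely supported sequences, the symmetric operator $U^*HU-\mathcal E$ is $\mathcal E$-bounded with relative bound $0$, uniformly in $\theta$. By the Kato--Rellich theorem, the self-adjoint operator $U^*HU$ has domain $D(\mathcal E)$, and the graph norms are uniformly equivalent. In other words, $U(\theta)$ is an isomorphism from $D(\mathcal E)$ onto $\cH^2$, with uniform bounds. This gives (a) in Definition \ref{def:red}, and (b) by interpolation. Property (c) follows from \eqref{rel}.

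$\bullet$ \emph{Continuity in operator norm.} Suppose now that Assumption \ref{A3} holds. We first show that
\begin{equation}\label{ule}
\|\psi^j_k\|\le C'\la k\ra^{-s/2}\qquad\text{for all }j,k .
\end{equation}
By Lemma \ref{lem:peak}(b), $E_j\ge-M$. If $E_j\le C'$, then \eqref{ule} follows from \eqref{sule}.

For large $E_j$, put $J=\lfloor E_j/2\rfloor$ and $N=\lfloor(E_j/2)^{1/(b\lambda)}\rfloor$. Then $J$ is an $N^\lambda$-window. By Lemma \ref{lem:gauge}, there is no $1$-peak $k'$ with $k_*<|k'|\le20N$. Lemma \ref{lem:peak}(a) then gives $\|\psi^j_k\|\le(2/|k|)^s$ for $2k_*\le|k|\le10N$. Since $R(E_j)\le10N$, the remaining values of $k$ are covered by \eqref{sule} and by $\|\psi^j_k\|\le1$. This proves \eqref{ule}.

By \eqref{eig} and \eqref{ule},
\begin{equation}\label{col}
\|\la T-E_j\ra\psi^j_k\|\le C'\la k\ra^{1-s/2}.
\end{equation}
In particular $\|(T-E_j)\psi^j(\theta)\|\le C'$. By \eqref{bessel}, each unit interval then contains at most $C'$ of the $E_j$. It follows that $\sum_j\|\la T-E_j\ra^{-1}f\|^2\le C'\|f\|^2$ for all $f\in L^2$. The Fourier coefficient $\hat U(k)$ has columns $\psi^j_k$, so
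\begin{equation}\label{op}
\begin{aligned}
|(f,\hat U(k)v)|&\le\sum_j|v_j|\,\|\la T-E_j\ra^{-1}f\|\,\|\la T-E_j\ra\psi_k^j\|\\
&\le C'\|f\|\,\|v\|\sup_j\|\la T-E_j\ra\psi_k^j\| .
\end{aligned}
\end{equation}
By \eqref{col}, $\sum_k\la k\ra\|\hat U(k)\|<\infty$. Hence $\cU$ is $C^1$ in operator norm.

$\bullet$ \emph{Closeness to the identity.} In case (i), remove from $\cD_\gamma$ all the sets $\mathcal B_{N_\nu}$, $\nu\ge0$. Their total measure is at most $C/N_0\le C\gamma$. Then $\nu_0=0$, and $C'$ can be replaced by $C_\gamma$.

Put $\eta=|P|_{3s}$. By Lemma \ref{lem:peak}(b), \eqref{eig} and \eqref{ule},
\[
\dist(E_j,\sigma(T))\le\eta,\qquad\|(k\cdot\om+T-E_j)\psi_k^j\|\le C_\gamma\eta\la k\ra^{-s/2}.
\]
Let $k\ne0$. If $\gamma|k|^{-n-1}\ge2\eta$, then $\dist(E_j-k\cdot\om,\sigma(T))\ge\gamma|k|^{-n-1}/2$. Otherwise $1\le2\eta|k|^{n+1}/\gamma$, and we use \eqref{ule}. In both cases $\|\psi_k^j\|\le C_\gamma\eta\la k\ra^{n+1-s/2}$, and therefore
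\[
\|\la T-E_j\ra\psi_k^j\|\le C_\gamma\eta\la k\ra^{n+2-s/2}.
\]
Since $\cU(\theta)-I=(U(\theta)-U(0))U(0)^*$ involves only the modes $k\ne0$, \eqref{op} gives $\|\cU-I\|_{C^1}\le C_\gamma\eta$. \qed

\section{Application to the linear Schr\"odinger equation}\label{S6}

For $W\in L^\infty(\R)$ we write $W_{ij}=\int Wh_ih_j$.

\subsection{Verification of Assumption \ref{A2}}

The point is that $W$ commutes with $x$. Because of this, $\Delta(W)$ is locally almost a Hankel matrix, and the entries of a bounded Hankel matrix are small on average.

\begin{lemm}\label{lem:pot}
If $P(\theta)$ is the multiplication by $V(\theta,\cdot)$ and $|P|_0\le M$, then Assumption \ref{A2} holds with $b=17$ and $L_0=L_0(M)$.
\end{lemm}

\begin{proof}
Consider $L^{17}$ consecutive nonnegative integers. Let $J_0\ge L^{17}/3$ be one in the middle, and put $R=L^7$. Recall that $\sqrt2\,xh_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$. For $W\in L^\infty$, the identity $\int W(xh_i)h_j=\int Wh_i(xh_j)$ thus reads
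\[
\sqrt{i+1}\,W_{i+1,j}+\sqrt i\,W_{i-1,j}=\sqrt{j+1}\,W_{i,j+1}+\sqrt j\,W_{i,j-1}.
\]
Let $J_0\le i,j\le J_0+2R$ and divide by $\sqrt{J_0}$. Each coefficient becomes $1+O(R/J_0)$, so
\[
|\Delta_{i+1,j-1}(W)-\Delta_{ij}(W)|\le C\|W\|_\infty R/J_0 .
\]
Moving along an antidiagonal, we obtain for $J_0\le i,j\le J_0+R$
\begin{equation}\label{hankel}
|\Delta_{ij}(W)|\le|\Delta_{J_0,\,i+j-J_0}(W)|+C\|W\|_\infty R^2/J_0 .
\end{equation}

Since $\|[W,S]\|\le2\|W\|_\infty$, each row of $\Delta(W)$ has $\ell^2$ norm at most $2\|W\|_\infty$. Put $d_m=\sum_k|\Delta_{J_0,m}(\hat V(k))|$. By the Cauchy--Schwarz inequality,
\[
\sum_{m=J_0}^{J_0+2R}d_m\le CM\sqrt R .
\]
Consider the integers $J=J_0+3pL$ with $1\le p\le R/(4L)$. When $|i-J|,|j-J|\le L$, the index $i+j-J_0$ ranges over subintervals of $[J_0,J_0+2R]$ which are disjoint for different $p$. On one of these subintervals, the sum of the $d_m$ is at most $CML/\sqrt R$.

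For the corresponding $J$, we apply \eqref{hankel} to $W=\hat V(k)$ and sum over $k$. For all $\theta$ and all $|i-J|,|j-J|\le L$, this gives
\[
|\Delta_{ij}(P(\theta))|\le CM(L^{-5/2}+L^{-3}).
\]
The right-hand side is at most $L^{-2}$ if $L\ge L_0(M)$.
\end{proof}

\subsection{Verification of Assumption \ref{A3}}

\begin{lemm}\label{lem:hol}
If $V$ is bounded and satisfies \eqref{holder}, then Assumption \ref{A3} holds for the multiplication by $V$, with $b=\lceil6/(\alpha-\delta)\rceil$.
\end{lemm}

\begin{proof}
Let $J\ge L^b/2$ and $|i-J|,|j-J|\le L$. Let $W$ be the convolution of $V(\theta,\cdot)$ with a mollifier at scale $\eta=J^{-1/2}$. Then
\[
|V-W|\le C\eta^\alpha\la x\ra^\delta,\qquad|W'|\le C\eta^{\alpha-1}\la x\ra^\delta .
\]
We have $\|\la x\ra^\delta h_m\|\le CJ^{\delta/2}$ for $m\le2J$, so $|\Delta_{ij}(V-W)|\le CJ^{(\delta-\alpha)/2}$.

The commutator of $W$ with the creation operator $(x-\partial_x)/\sqrt2$ is $W'/\sqrt2$. That is,
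\[
\sqrt{j+1}\,W_{i,j+1}-\sqrt i\,W_{i-1,j}=(W')_{ij}/\sqrt2 .
\]
Dividing by $\sqrt J$, we get $|\Delta_{ij}(W)|\le CL/J+CJ^{(\delta-\alpha)/2}$. Altogether $|\Delta_{ij}(V)|\le CL^{-3}$, which is at most $L^{-2}$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:norm}]
Take $b$ from Lemma \ref{lem:pot} or Lemma \ref{lem:hol}, and let $r=3s+n+1$. Then $|V|_{3s}<\infty$. A window for $V$ is a window for $\eps V$ when $|\eps|\le1$. So the constants in the assumptions are uniform for $P=\eps V$, $|\eps|\le1$, and case (i) of Theorem \ref{thm:abs} applies.

If $n=1$ and $\eps$ is arbitrary, we apply the lemmas to $\eps V$ and use case (ii). We then let $\gamma\to0$ and $\Pi\uparrow\R$ along sequences.
\end{proof}

\section{An example}\label{S7}

We now prove Theorem \ref{thm:ex}. Suppose that \eqref{conj} holds with $\cU$ invertible and continuous in norm. Then $\cU^{\pm1}$ are uniformly continuous and the middle factor is bounded uniformly in $t$. This contradicts \eqref{noneq}, so it is enough to prove \eqref{noneq}.

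The potential is a sum of pieces with disjoint supports. Each piece shifts the distance between two high energy levels and couples them through a single Fourier mode in $\theta$.

\subsection{The elementary pieces}

Write $x=\sqrt{2J+1}\cos\phi$ and set
\[
\Phi_J(x)=\int_x^{\sqrt{2J+1}}\sqrt{2J+1-y^2}\,dy=\tfrac14(2J+1)(2\phi-\sin2\phi).
\]
The Plancherel--Rotach formula \cite[Theorem 8.22.9]{Sze} states that, as $J\to\infty$ and uniformly for $\phi$ in compact subsets of $(0,\pi)$,
\begin{equation}\label{PR}
h_J(x)=\sqrt{2/\pi}\,(2J+1-x^2)^{-1/4}\big(\cos(\Phi_J(x)-\pi/4)+O(1/J)\big).
\end{equation}
Since $\partial_J\Phi_J(x)=\phi$ at fixed $x$, we have $\Phi_{J+l}(x)=\Phi_J(x)+l\phi+o(1)$ for fixed $l$.

Fix a nonzero $\chi\in C_0^\infty((\pi/4,\pi/3))$ with $0\le\chi\le1$, and put
\[
W_J(x)=\chi(\phi)\sin2\Phi_J(x),\qquad Z_{J,l}(x)=\chi(\phi)\cos l\phi .
\]
These functions are supported in $\sqrt{2J+1}\,[1/2,1/\sqrt2]$. If $J\ge l^2$, their derivatives of order $m$ are bounded by $C_m|x|^m$.

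Insert \eqref{PR} and use $\phi$ as the integration variable. The terms which oscillate with $\Phi_J$ tend to $0$ by integration by parts. For each $l\ge1$ we find, as $J\to\infty$,
\begin{align*}
(h_J,W_Jh_J)-(h_{J+l},W_Jh_{J+l})&\longrightarrow d_l:=\frac1\pi\int\chi(\phi)\sin^2l\phi\,d\phi,\\
(h_{J+l},Z_{J,l}h_J)&\longrightarrow\frac1\pi\int\chi(\phi)\cos^2l\phi\,d\phi .
\end{align*}
Both limits are positive, and they tend to a positive number as $l\to\infty$. So they are at least $2c_0$ for some $c_0>0$ independent of $l$.

For $|\tau|\le1/2$, let $\mu_j(\tau,J)$ and $\varphi_j(\tau,J)$, $j\ge0$, be the eigenvalues and real unit eigenfunctions of $T+\tau W_J$. With a suitable choice of signs, perturbation theory gives, uniformly in $j$ and $J$,
\[
\mu_j=2j+1+\tau(h_j,W_Jh_j)+O(\tau^2),\qquad\|\varphi_j-h_j\|\le C|\tau| .
\]
The functions $g_{J,l}(\tau)=\mu_{J+l}-\mu_J-2l$ are $2$-Lipschitz and vanish at $0$. By the Arzel\`a--Ascoli theorem and a diagonal argument, there is an infinite set $\mathcal J\subset\N$ along which $g_{J,l}$ converges uniformly to a limit $g_l$, for each $l$. We have $g_l(\tau)=-d_l\tau+O(\tau^2)$ uniformly in $l$. Hence, for all small $\tau_0>0$ and all $l\geq1$,
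\begin{equation}\label{onto}
g_l([-\tau_0,\tau_0])\supset[-c_0\tau_0,c_0\tau_0].
\end{equation}

We also need two bounds, uniform in $\tau$ and $J$. First, $\|x\varphi_j\|^2\le2j+2$. Second, $\|\varphi_j\|_{L^2(-R,R)}\to0$ as $j\to\infty$, for each $R$. Indeed, \eqref{PR} gives this for the Hermite functions. Since $\|(T-2j-1)\varphi_j\|\le1$, the function $\varphi_j$ is within $1/L$ of its projection on the $h_i$ with $|i-j|\le L$, for every $L\ge1$, and the claim follows.

\subsection{Definition of the potential}

Let $\beta_q=e^{-q^5}$ for $q\ge1$. List, in order of nondecreasing $q$, all the quadruples $(q,p,l,a)$ in which $q,p,l$ are integers and
\[
1\le p\le q^4,\qquad1\le l\le q^5,\qquad a\in\beta_q^2\Z\cap[-1/q,1/q].
\]
There are finitely many for each $q$. To the $m$-th quadruple we attach an integer $J=J_m\in\mathcal J$ and the function
\[
V_m(\theta,x)=aW_J(x)+\beta_q\cos(p\theta)Z_{J,l}(x),
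\]
and we set $V=\sum_mV_m$. By the previous subsection, we can choose the $J_m$ inductively, growing so fast that the following hold for each $m$.
\begin{enumerate}
\item $J\ge l^2$, and the supports in $x$ of the different pieces are disjoint.
\item $\sup|g_{J,l}-g_l|\le\beta_q^2$ and $(h_{J+l},Z_{J,l}h_J)\ge c_0$.
\item For $|\tau|\le1/2$, the functions $\varphi_J(\tau,J)$ and $\varphi_{J+l}(\tau,J)$ have $L^2$ norm at most $\beta_q^2$ on the union of the supports of the other pieces.
\end{enumerate}
In (3), the earlier pieces are handled by taking $J_m$ large. The later ones are handled by the bound on $\|x\varphi_j\|$.

We have $|V|\le2$ for real $\theta$. The amplitudes $a$ and $\beta_q$ tend to $0$, and $\beta_qe^{\sigma q^4}$ is bounded for each $\sigma$. So $V$ has the regularity and the decay stated in Theorem \ref{thm:ex}.

\subsection{Proof of Theorem \ref{thm:ex}}

Fix $\eps\ne0$. Since $V$ is even in $\theta$, we may assume that $\om>0$. Let $q$ be large. Below, $o(1)$ refers to $q\to\infty$ and is uniform in $\theta$.

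By Dirichlet's theorem there are integers $1\le p'\le q^3$ and $l'$ with $|p'\om-2l'|\le2q^{-3}$. Then $p=qp'$ and $l=ql'$ satisfy
\[
q\le p\le q^4,\qquad1\le l\le q^5,\qquad|p\om-2l|\le2q^{-2}.
\]
By \eqref{onto} with $\tau_0=|\eps|/q$, there is $|a'|\le1/q$ such that $g_l(\eps a')=p\om-2l$. Put $\beta=\beta_q$ and choose an admissible $a$ with $|a-a'|\le\beta^2$. Let $m$ be the index of $(q,p,l,a)$, and $J=J_m$.

Denote by $(\mu,\varphi)$ and $(\mu',\varphi')$ the eigenpairs of $T+\eps aW_J$ with indices $J$ and $J+l$. By (2),
\begin{equation}\label{tune}
|\mu'-\mu-p\om|\le(2|\eps|+1)\beta^2,\qquad z:=(\varphi',Z_{J,l}\varphi)\ge c_0/2 .
\end{equation}
The remaining part of the Hamiltonian is
\[
Y(t)=\eps\beta\cos(p\theta+p\om t)Z_{J,l}+\eps(V-V_m)(\theta+t\om).
\]
By (3), both $\|Y(t)\varphi\|$ and $\|Y(t)\varphi'\|$ are at most $\eta:=|\eps|(\beta+2\beta^2)$.

Let $u(t)=\cS(t,\theta)\varphi$. Duhamel's formula gives $\|u(t)-e^{-it\mu}\varphi\|\le t\eta$ for $t\ge0$. Moreover,
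\[
\frac d{dt}\Big[e^{it\mu'}(\varphi',u(t))\Big]=-ie^{it\mu'}(Y(t)\varphi',u(t)).
\]
Since $(\varphi',\varphi)=0$, it follows that
\begin{equation}\label{duh}
\Big|e^{it\mu'}(\varphi',u(t))+i\int_0^te^{it'(\mu'-\mu)}(\varphi',Y(t')\varphi)\,dt'\Big|\le\frac{t^2\eta^2}2 .
\end{equation}

Take $t=c_0/(4|\eps|\beta)$. The right-hand side of \eqref{duh} is then $c_0^2/32+o(1)$. By \eqref{tune},
\[
\int_0^te^{it'(\mu'-\mu)}\cos(p\theta+p\om t')\,dt'=\frac t2e^{-ip\theta}+O(1),
\]
and by (3) the term $\eps(V-V_m)$ contributes $O(t\beta^2)=o(1)$ to the integral in \eqref{duh}. That integral is therefore equal to $\mathrm{sgn}(\eps)\,\frac{c_0z}8e^{-ip\theta}+o(1)$. Comparing $\theta=0$ with $\theta=\pi/p$, we conclude that
\[
\|\cS(t,\pi/p)-\cS(t,0)\|\ge\frac{c_0z}4-\frac{c_0^2}{16}-o(1)\ge\frac{c_0^2}{16}-o(1).
\]
Since $p\ge q\to\infty$, this proves \eqref{noneq}. \qed

\end{document}
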